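\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand\E{\mathbf{E}}
\newcommand\Mod{\mathrm{Mod}}
\newcommand\eps{\varepsilon}

\title[Mapping class groups and super-reflexive spaces]{Fixed points for mapping class groups acting on super-reflexive Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be any super-reflexive Banach space. We prove that mapping class groups of sufficiently large genus, and all their finite index subgroups, fix a point whenever they act on $E$ by affine isometries. The same holds for affine actions with a prescribed Lipschitz bound. It follows that the finite Schreier graphs of these groups are expanders with respect to $E$. The proof shares a convexity argument with the averaging method of Oppenheim and of de Laat and de la Salle, but applies to groups that contain no Heisenberg subgroup.
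\end{abstract}

\maketitle

\section{Introduction}
Following Bader, Furman, Gelander and Monod \cite{BFGM}, one says that a group has property F$_E$ if it cannot act by affine isometries on the Banach space $E$ without fixing a point. For countable groups and Hilbert spaces, this is Kazhdan's property (T). For super-reflexive spaces, that is, spaces isomorphic to uniformly convex ones, it is a much stronger requirement. Indeed, every hyperbolic group, with or without property (T), acts properly on some $\ell^p$ with $1<p<\infty$ \cite{Yu}.

There are two main ways to establish F$_E$ far from Hilbert spaces. Spectral criteria can be transferred from Hilbert spaces to the so-called uniformly curved spaces \cite{dLdlS21}. To reach all super-reflexive spaces, one has relied on nilpotent subgroups. This is how Oppenheim \cite{Opp} treated $\mathrm{SL}_n(\mathbf Z)$ for $n\ge4$, and how de Laat and de la Salle \cite{dLdlS} treated all higher rank simple Lie groups with finite centre and their lattices.

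Mapping class groups are often compared with higher rank lattices, and the question of their rigidity is an old one; see \cite{Ivanov}. Property (T) fails in genus $2$ \cite{Tah}. Its failure in every genus was announced in \cite{And}, but the current version of that preprint restricts the claim to genus at most $4$. Nowak \cite{Nowak} recently proved property (T) for certain infinite quotients, and he lists the problem for the groups themselves as open. Concerning actions on general super-reflexive spaces, which are the subject of this article, we know of no earlier fixed point theorem. Our main result is the following. Here $\Mod_g$ is the mapping class group of a connected oriented surface of genus $g$ that is closed, or has one boundary component, or has one puncture.

\begin{thmA}\label{thm:A}
Let $E$ be a super-reflexive Banach space, and let $\lambda\ge1$. There is $g_0$ such that the following holds for all $g\ge g_0$ and all finite index subgroups $\Gamma<\Mod_g$: every action of $\Gamma$ on $E$ by $\lambda$-Lipschitz affine maps has a fixed point. In particular, $\Gamma$ has property F$_E$.
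\end{thmA}

Property (T) is a special case. It is not used in the proof, and by Yu's theorem it could not by itself give the conclusion, even for $\ell^p$.

The genus depends on $E$ only through convexity constants. For $q\ge2$ and $0<\gamma\le1$, call $E$ \emph{$(q,\gamma)$-uniform} if the inequality
\begin{equation}\label{eq:uc}
\Big\|\frac{x+y}2\Big\|^q+\gamma\Big\|\frac{x-y}2\Big\|^q\le\frac{\|x\|^q+\|y\|^q}2
\end{equation}
holds in both $E$ and $E^*$. By Clarkson's inequalities, every $L^p$-space with $1<p<\infty$ is $(\max(p,\frac p{p-1}),1)$-uniform. We deduce Theorem~\ref{thm:A} by renorming from the next statement.

\begin{thmA}\label{thm:B}
For all $q$ and $\gamma$ there is $g_0$ such that, for $g\ge g_0$, the group $\Mod_g$ has property F$_E$ for every $(q,\gamma)$-uniform space $E$.
\end{thmA}

We do not compute $g_0$, and we do not obtain one genus that works for all $E$. The latter would have a drastic consequence already for the spaces $\ell^p$. If all hyperbolic groups are residually finite, then mapping class groups have infinite hyperbolic quotients \cite{BHMS}, and so each of them fails F$_{\ell^p}$ for large $p$. A bound independent of $p$ would therefore yield a hyperbolic group that is not residually finite.

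We record two consequences. The definition of an expander with respect to $E$ is recalled in Section~\ref{sec:exp}.

\begin{corA}\label{cor:C}
Let $E$ be a super-reflexive Banach space and $H$ a hyperbolic group. If $g$ is large enough, then every finite index subgroup $\Gamma<\Mod_g$ has the following properties.
\begin{enumerate}[(i)]
\item For any finite generating set, the finite Schreier graphs of $\Gamma$ are expanders with respect to $E$.
\item Every homomorphism $\Gamma\to H$ has finite image.
\end{enumerate}
\end{corA}

\subsection{Strategy of proof}
We use a convexity alternative from \cite{dLdlS}, which builds on \cite{Opp}. There, as here, one works directly with the affine action, and moves a point by averaging it over many small subgroups in a prescribed order. Uniform convexity gives an alternative at each step: either some norm drops, or some vector is almost invariant. In the second case, a commutator relation passes the invariance on to a central element; see \cite[Lemma 4.2 and Proposition 4.3]{dLdlS}.

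In \cite{dLdlS} this happens inside Heisenberg groups, and the alternative can be repeated because a one-parameter subgroup has many scales. Nilpotent subgroups of $\Mod_g$ are virtually abelian, so neither ingredient is available here. Our central element is a Dehn twist, and the lantern relation takes the place of the Heisenberg relation. The repetitions come from disjoint subsurfaces. The weaker the convexity of $E$, the more repetitions are needed, and this is why $g_0$ depends on $E$.

We arrange the $n$ handles of the surface in a row. There are \emph{short} generators, which join neighbouring handles, and \emph{long} ones, which join arbitrary pairs of handles. The proof has two local ingredients.
\begin{itemize}
\item If a point is almost fixed by the groups of two families of handles, then averaging over a few of these handles makes it almost fixed by the group of all the remaining ones (Proposition~\ref{prop:link}).
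\item Among $(k/\eps)^C$ handles there are $k$ on which averaging reduces the displacement by a factor $\eps$ (Proposition~\ref{prop:small}).
\end{itemize}
From these we derive two global steps. Starting from a point moved by at most $1$ by the short generators, we find one moved by $n^{o(1)}$ by the long generators. We then find one moved by $n^{-\kappa+o(1)}$ by the short generators, where $\kappa>0$. For large $n$, iteration gives a Cauchy sequence that converges to a fixed point.

Some further ideas are borrowed. The abundance of commuting generators in large rank is central to the proof of property (T) for $\mathrm{Aut}(F_n)$ by Kaluba, Kielak and Nowak \cite{KKN}; see also the large rank criterion of Fournier-Facio, Sauer and Schesler \cite{FSS} and the limiting argument of Nitsche described there. These are Hilbert space arguments. Lemma~\ref{lem:lantern} is a quantitative form of Bridson's observation that Dehn twists have translation length zero in genus at least $3$ \cite{Bri}. The first part of Lemma~\ref{lem:Q} is in the spirit of Brunel and Sucheston \cite{BS}. Lemma~\ref{lem:glue} was suggested by Gervais's presentation \cite{Ger}, whose relations other than commutations live in genus one.

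\subsection{Organization}
Section~\ref{sec:prelim} fixes notation and collects the facts that we need about convexity and surfaces. Section~\ref{sec:comm} deals with commuting subgroups. The two local results are proved in Sections~\ref{sec:link} and~\ref{sec:small}, and they are combined in Section~\ref{sec:global} to prove Theorem~\ref{thm:B}. Theorem~\ref{thm:A} and Corollary~\ref{cor:C} follow in Sections~\ref{sec:A} and~\ref{sec:exp}.

\section{Preliminaries}\label{sec:prelim}
Until the end of Section~\ref{sec:global}, $E$ is a real $(q,\gamma)$-uniform space and all actions are by affine isometries. Constants implied by $\lesssim$, by $O(\cdot)$ or by the word ``bounded'' depend only on $q$ and $\gamma$. So do the positive constants $C$ and $\kappa$, which may change from line to line.

\subsection{Affine actions and averages}
We write $\pi$ for the linear part of an action, and $b_\xi(g)=g\cdot\xi-\xi$. Thus $b_\xi(gh)=b_\xi(g)+\pi(g)b_\xi(h)$. The function $\xi\mapsto\|b_\xi(g)\|$ is convex and $2$-Lipschitz. If $g$ and $h$ commute, then
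\begin{equation}\label{eq:sym}
(\pi(h)-1)b_\xi(g)=(\pi(g)-1)b_\xi(h).
\end{equation}
A vector $v$ is \emph{$\eps$-invariant} under a set $S$ if $\|\pi(s)v-v\|\le\eps$ for all $s\in S$. We use the same term for functionals.

A \emph{measure} is always a finitely supported probability measure on the group. We put $\mu\cdot\xi=\sum_g\mu(g)\,g\cdot\xi$. The map $\xi\mapsto\mu\cdot\xi$ is $1$-Lipschitz, so
\begin{equation}\label{eq:radius}
\|\mu_1\cdots\mu_r\cdot\xi-\xi\|\le\sum_i\|\mu_i\cdot\xi-\xi\|.
\end{equation}
If $g$ commutes with the support of $\mu$, then
\begin{equation}\label{eq:commute}
b_{\mu\cdot\xi}(g)=\pi(\mu)b_\xi(g),\quad\text{and hence}\quad\|b_{\mu\cdot\xi}(g)\|\le\|b_\xi(g)\|.
\end{equation}
We use this constantly in the following way. Suppose that the supports of $\mu_1,\dots,\mu_r$ commute with one another. To bound the displacement of $\mu_1\cdots\mu_r\cdot\xi$ by $g$, we may discard every $\mu_i$ whose support commutes with $g$.

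\subsection{Uniform convexity}
For $v\in E$, let $v^*\in E^*$ be the functional with $\|v^*\|=\|v\|$ and $\langle v^*,v\rangle=\|v\|^2$.

\begin{lemma}\label{lem:dual}
Let $\|v\|\le2$ and $\beta=\|v\|^2-\langle v^*,\pi(g)v\rangle$. Then both $\|\pi(g)v-v\|$ and $\|v^*\circ\pi(g)-v^*\|$ lie between $\beta/2$ and $C\beta^{1/q}$.
\end{lemma}
\begin{proof}
The lower bounds are clear. Evaluating $v^*$ on $x=\frac12(v+\pi(g)v)$ gives $\|x\|\|v\|\ge\|v\|^2-\beta/2$. So $\|x\|^2\ge\|v\|^2-\beta$, and $\|v\|^q-\|x\|^q\lesssim\beta$. Now apply \eqref{eq:uc}. The argument in $E^*$ is the same.
\end{proof}

For a finite set $S$, let $\mu_S$ be the average of the point mass at $1$ and the uniform measure on $S$. The next lemma is our form of the alternative from \cite[Section 3]{dLdlS}.

\begin{lemma}\label{lem:alt}
Let $S_1,\dots,S_N$ be sets with at most $s$ elements, and let $v\in E$. Put $v_t=\pi(\mu_{S_{t-1}}\cdots\mu_{S_1})v$. Then
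\[
\sum_{t=1}^N\sum_{h\in S_t}\|\pi(h)v_t-v_t\|^q\lesssim s\|v\|^q.
\]
\end{lemma}
\begin{proof}
By convexity and \eqref{eq:uc}, $\|v_{t+1}\|^q\le\|v_t\|^q-\gamma2^{-q}s^{-1}\sum_{h\in S_t}\|\pi(h)v_t-v_t\|^q$. Sum over $t$.
\end{proof}

This lets us replace an almost fixed point by an average along a given orbit.

\begin{lemma}\label{lem:convert}
Suppose that $\|\zeta-\xi\|\le R$ and that $\|b_\zeta(s)\|\le\eps$ for all $s\in S$. For every $N\ge1$ there is $t<N$ such that $\eta=\mu_S^t\cdot\xi$ satisfies
\[
\|\eta-\xi\|\le2R+N\eps\quad\text{and}\quad\max_{s\in S}\|b_\eta(s)\|\lesssim N\eps+R(|S|/N)^{1/q}.
\]
\end{lemma}
\begin{proof}
We have $\eta=\mu_S^t\cdot\zeta+\pi(\mu_S^t)(\xi-\zeta)$ and $\|\mu_S^t\cdot\zeta-\zeta\|\le t\eps$. Choose $t$ by applying Lemma~\ref{lem:alt} to $\xi-\zeta$.
\end{proof}

By Pisier's inequalities \cite{Pis75,Pis16}, the differences $d_i$ of a finite $E$-valued martingale with final value $F$ satisfy $\sum\E\|d_i\|^q\lesssim\E\|F\|^q$ and $\E\|F-\E F\|^p\lesssim\sum\E\|d_i\|^p$, where $1/p=1-1/q$. Applied to the coordinate filtration of a cube, they give the following.

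\begin{lemma}\label{lem:cube}
Let $F\colon\{0,1\}^r\to E$, and give the cube its uniform measure.
\begin{enumerate}[(i)]
\item $\sum_i\big\|\E[F\mid x_i=1]-\E[F\mid x_i=0]\big\|^q\lesssim\max\|F\|^q$.
\item If changing one coordinate changes $F$ by at most $1$, then $\E\|F-\E F\|\lesssim r^{1-1/q}$.
\end{enumerate}
\end{lemma}

\subsection{Handles and twists}
Our reference for surfaces is \cite{FM}. Remove from a disc $2n$ very small round holes whose centres lie on a circle, and label them $1^-,1^+,\dots,n^-,n^+$ in cyclic order. Glue the boundary of $i^-$ to that of $i^+$ for each $i$. This gives an oriented surface $\Sigma_n$ of genus $n$ with one boundary component. The elements of $[n]=\{1,\dots,n\}$ are called \emph{handles}. We write $I<J$ if all handles of $I$ precede all handles of $J$, and we abbreviate sets in subscripts, writing $ij$ for $\{i,j\}$.

The \emph{convex curve} around a set of holes is the boundary of a thin neighbourhood of their convex hull. For non-empty $I\subset[n]$ we use the following notation.
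\begin{itemize}
\item $\Sigma_I$ is the subsurface of genus $|I|$ bounded by the convex curve around all holes $i^\pm$ with $i\in I$, and $G_I<\Mod(\Sigma_n)$ is its mapping class group.
\item $z_I$ is the convex curve around the holes $i^+$ with $i\in I$, and $T_I$ is the Dehn twist about it. We put $T_\emptyset=1$.
\item $y_i$ is the closed curve given by the segment from $i^-$ to $i^+$, and $Y_i$ is the twist about it.
\item $S_I=\{T_i,Y_i,T_{ij}:i,j\in I\}$ and $\delta_I(\xi)=\max_{s\in S_I}\|b_\xi(s)\|$.
\end{itemize}
Lengths of elements of $G_I$ refer to $S_I$. Two disjoint sets of handles are \emph{unlinked} if one lies in a single cyclic gap of the other. We need the following standard facts.

\smallskip
\noindent\textbf{Generation.} The set $S_I$ generates $G_I$, and the sets $S_{\{i,i+1\}}$ together generate $\Mod(\Sigma_n)$. Indeed, conjugating $T_{\{i,i+1\}}$ by a half twist in $G_{i+1}$ gives the twist about the convex curve around $i^+$ and $(i+1)^-$. These twists, with the $T_i$ and $Y_i$, are the Lickorish generators. A bijection $I\to J$ that preserves the cyclic order induces an isomorphism $G_I\to G_J$ that respects all the named twists.

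\smallskip
\noindent\textbf{Commutation.} If $I$ and $J$ are unlinked, then $G_I$ and $G_J$ commute. If $I\subset J$, then $T_I$ and $T_J$ commute. The twists $Y_i$ and $T_I$ commute if $i\notin I$, and they satisfy the braid relation if $i\in I$.

\smallskip
\noindent\textbf{Moves.} Fix $i\ne j$ and one of the two cyclic gaps of $\{i,j\}$. For non-empty $K,K'\subset\{i,j\}$ there is $f\in G_{ij}$ of bounded length such that
\[
fT_{I\cup K}f^{-1}=T_{I\cup K'}\quad\text{for every subset $I$ of that gap, including }I=\emptyset.
\]
If $K=\{i\}$ and $K'=\{j\}$, we may also require $fY_if^{-1}=Y_j$, so that $fS_{I\cup i}f^{-1}=S_{I\cup j}$. To see this, note that for $I\neq\emptyset$ the two curves agree outside $\Sigma_{ij}$ after an isotopy. They meet $\Sigma_{ij}$ in non-separating arcs that have the same endpoints, do not depend on $I$, and close up to $z_K$ and $z_{K'}$. The change of coordinates principle then provides $f$. We call $f$ a \emph{move}.

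By using moves, we see that $T_I$ has length $O(|I|)$, and that
\begin{equation}\label{eq:path}
\delta_{\{i_0,i_m\}}(\xi)\lesssim\sum_{t=1}^m\delta_{\{i_{t-1},i_t\}}(\xi)
\end{equation}
for every sequence of handles, with a constant independent of $m$.

\smallskip
\noindent\textbf{Lantern relation.} Let $I,J,K$ be non-empty sets that follow one another in this cyclic order. With the appropriate choice of handedness for all twists,
\begin{equation}\label{eq:lantern}
T_{I\cup J}T_{I\cup K}T_{J\cup K}=T_IT_JT_KT_{I\cup J\cup K}.
\end{equation}
Each factor on the right commutes with all seven twists. In terms of the elements $B(I,J)=B(J,I)=T_{I\cup J}T_I^{-1}T_J^{-1}$, the relation reads
\begin{equation}\label{eq:push}
B(I,J)B(I,K)=B(I,J\cup K).
\end{equation}

From now on, we fix an action of $\Mod(\Sigma_n)$ on $E$. The following lemma is our substitute for the Heisenberg relation.

\begin{lemma}\label{lem:lantern}
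Let $I\ne\emptyset$ be unlinked with a pair $\{c,c'\}$, and put $S=S_{cc'}\cup\{T_{I\cup c}\}$.
\begin{enumerate}[(i)]
\item $T_I$ is a word of bounded length in $S$.
\item If $\varphi\in E^*$ is $\eps$-invariant under $S$ and $\max_{s\in S}\|b_\xi(s)\|\le M$, then $|\langle\varphi,b_\xi(T_I)\rangle|\lesssim\eps M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the lantern relation for $I,\{c\},\{c'\}$. By moves, its six twists other than $T_I$ are bounded words in $S$. This gives (i).

The function $\chi(g)=\langle\varphi,b_\xi(g)\rangle$ is additive on bounded words in $S$, up to $O(\eps M)$. Each of the six twists satisfies the braid relation with $Y_c$ or $Y_{c'}$, and $T_{cc'}$ does so with both. Hence $\chi$ takes the same value on all six, up to $O(\eps M)$. Three of them stand on each side of \eqref{eq:lantern}, which gives (ii).
\end{proof}

\section{Commuting subgroups}\label{sec:comm}

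\subsection{Sublinear growth of products}
The gain in our final estimate comes from the following lemma.

\begin{lemma}\label{lem:sublinear}
Let $J_1,\dots,J_r$ be pairwise unlinked sets of $k\ge3$ handles with $\delta_{J_i}(\xi)\le1$. If $g_i\in G_{J_i}$ has length at most $\ell$, then $\|b_\xi(g_1\cdots g_r)\|\le C_k\,\ell\,r^{1-1/q}$, where $C_k$ depends only on $k,q,\gamma$.
\end{lemma}
\begin{proof}
In $\Mod(\Sigma_k)$ we have $T_1=(T_{12}T_2^{-1})(T_{13}T_3^{-1})(T_{23}T_{123}^{-1})$. In each bracket the two curves are disjoint and have connected complement. Some mapping class therefore exchanges them, and it conjugates the bracket to its inverse. All generators are conjugate to $T_1$. So it suffices to bound $b_\xi(a_1\cdots a_r)$ when $h_ia_ih_i^{-1}=a_i^{-1}$ and the lengths of $a_i,h_i\in G_{J_i}$ are bounded in terms of $k$.

For $x\in\{0,1\}^r$, put $F(x)=\prod a_i^{x_i}\cdot\xi$ and $F'(x)=\prod h_i^{x_i}\cdot\xi$. Let $x,x'$ be independent and uniform, and let $y_i=|x_i-x_i'|$, so that $y$ is uniform too. The elements $a=\prod a_i^{1-2y_i}$ and $h=\prod h_i^{x_i-x_i'}$ satisfy $hah^{-1}=a_1\cdots a_r$. Hence
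\[
\|b_\xi(a_1\cdots a_r)\|\le\|F(1-y)-F(y)\|+2\|F'(x)-F'(x')\|.
\]
Take expectations and apply Lemma~\ref{lem:cube}(ii).
\end{proof}

\subsection{Local points}
\begin{defn}
A point $\xi$ is \emph{$\rho$-local} on $D\subset[n]$ if, for all unlinked $I,J\subset D$ and all $g\in S_I$, the vector $b_\xi(g)$ is $\rho$-invariant under $S_J$.
\end{defn}
For such a point, and for $g\in G_I$ and $h\in G_J$ of lengths $|g|$ and $|h|$, the cocycle relation gives
\begin{equation}\label{eq:local}
\|(\pi(h)-1)b_\xi(g)\|\le|g||h|\rho.
\end{equation}

\begin{prop}\label{prop:local}
There is $C$ such that the following holds for $d\ge2$ and $0<\rho\le\frac12$. If $|I|\ge(d/\rho)^C$ and $\delta_I(\xi)\le1$, then there are $D\subset I$ with $|D|=d$ and a measure $\mu$ on $G_I$ such that $\eta=\mu\cdot\xi$ is $\rho$-local on $D$, with $\delta_D(\eta)\le1$ and $\|\eta-\xi\|\le(d/\rho)^C$.
\end{prop}
\begin{proof}
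We average twice. The integers $m$ and $N$ will be chosen at the end.

Choose subsets $I_{l,t}\subset I$ for $l\le d$ and $t\le N$, each with $2m+1$ handles, that follow one another in lexicographic order. Let $t_1,\dots,t_d$ be independent and uniform in $[N]$. Put $I_l=I_{l,t_l}$, let $\nu_l$ be the product of the measures $\mu_{S_{I_{l,t}}}$ with $t<t_l$, and let $\zeta=\nu_1\cdots\nu_d\cdot\xi$. The supports of the $\nu_l$ commute with one another and with the group of $I_1\cup\dots\cup I_d$. If $h\in S_{I_l}$ and $g$ is a generator for $\bigcup_{l'\ne l}I_{l'}$, then by \eqref{eq:commute},
\[
\|(\pi(h)-1)b_\zeta(g)\|\le\|(\pi(h)-1)\pi(\nu_l)b_\xi(g)\|.
\]
Apply Lemma~\ref{lem:alt} in the variable $t_l$, keeping the others fixed. It shows that the sum of the $q$-th powers of these norms, over all $l,g,h$, has expectation $O(d^3m^4/N)$. Fix the $t_l$ so that all these norms are at most $\rho_1=C(d^3m^4/N)^{1/q}$.

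Write $I_l=\{c_l^{-m}<\dots<c_l^m\}$, and put $c_l=c_l^0$ and $D=\{c_1,\dots,c_d\}$. For $l<d$ and $1\le j\le m$, let $\Theta_{l,j}$ be the twist $T_{\{c_l^j,c_{l+1}^{-j}\}}$. These twists commute with one another and with $G_D$. Let $j_l$ be uniform in $[m]$, let $\nu_l'$ be the product of the measures $\mu_{\{\Theta_{l,j}\}}$ with $j>j_l$, and put $\eta=\nu'_1\cdots\nu'_{d-1}\cdot\zeta$. Then $\delta_D(\eta)\le1$ and $\|\eta-\xi\|\le d(N+m)$.

Let $g\in S_{D\setminus\{c_l,c_{l+1}\}}$ and $v=b_\zeta(g)$. The twist $T_{c_lc_{l+1}}$ is conjugate to $\Theta_{l,j_l}$ by two moves, one in $I_l$ and one in $I_{l+1}$. These moves commute with the support of $\nu_l'$, and $v$ is $O(\rho_1)$-invariant under them. Therefore
\[
\|(\pi(T_{c_lc_{l+1}})-1)b_\eta(g)\|\le\|(\pi(\Theta_{l,j_l})-1)\pi(\nu'_l)v\|+O(\rho_1).
\]
By Lemma~\ref{lem:alt}, we can fix the $j_l$ so that all these norms are $O(\rho_2)$, where $\rho_2=\rho_1+(d^3/m)^{1/q}$. Moreover, $b_\eta(g)$ is $\rho_1$-invariant under $S_{c_l}$ for every $g\in S_{D\setminus c_l}$.

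Now let $g\in S_J$ and $h\in S_{J'}$, where $J,J'\subset D$ are unlinked and have at most two elements each. One of the two sets spans an interval of $D$ that avoids the other. By \eqref{eq:sym}, we may assume that it is $J'$. By moves, $h$ is a word of length $O(d)$ in the generators $T_{c_l},Y_{c_l},T_{c_lc_{l+1}}$ of that interval. So $\eta$ is $O(d\rho_2)$-local on $D$. It remains to take $m$, and then $N$, to be large powers of $d/\rho$.
\end{proof}

\section{Joining two families of handles}\label{sec:link}
Let $L$ and $R$ be unlinked sets of handles. We list $L\cup R$ in cyclic order, starting with $L$. The \emph{$j$ inner handles} of each set are the last $j$ handles of $L$ and the first $j$ handles of $R$. In this section we prove the following result.

\begin{prop}\label{prop:link}
There is an integer $k_1=k_1(q,\gamma)\ge3$ with the following property. Let $\ell\ge1$ and $|L|,|R|>k_1\ell$. Let $U$ consist of the $k_1\ell$ inner handles of each set. Then there is a measure $\psi$ on $G_U$ such that for all $\xi$, with $M=\delta_{L\cup R}(\xi)$ and $\delta=\delta_L(\xi)+\delta_R(\xi)$,
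\[
\delta_{(L\cup R)\setminus U}(\psi\cdot\xi)\lesssim2^{-\ell}M+\delta\qquad\text{and}\qquad\|\psi\cdot\xi-\xi\|\lesssim M+\ell\delta.
\]
Moreover, $\psi$ is a product of $\ell$ measures, each supported on words of bounded length in $2k_1$ handles of $U$.
\end{prop}

It follows by iterating the next lemma.

\begin{lemma}\label{lem:half}
There are $k_1\ge3$ and $C$ such that, for $\ell=1$ and with the notation above, some measure $\psi$ on words of bounded length in $G_U$ satisfies $\delta_{(L\cup R)\setminus U}(\psi\cdot\xi)\le\frac12M+C\delta$ for all $\xi$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:link} assuming Lemma~\ref{lem:half}]
Apply the lemma $\ell$ times, each time removing from $L$ and $R$ the handles just used. By \eqref{eq:commute}, $\delta$ does not increase. The successive values of $M$ satisfy $M_{j+1}\le\frac12M_j+C\delta$, and step $j$ moves the point by $O(M_j)$.
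\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:half}]
Write $k=k_1$. The implied constants in this proof do not depend on $k$. Relabel so that $L=\{\dots,-2,-1\}$ and $R=\{1,2,\dots\}$. Put $I_t=\{\pm1,\dots,\pm t\}$ and $\Theta_t=T_{I_t}$. These twists commute with one another. For $1\le t\le k-2$, let
\[
\psi_t=\mu_{\{\Theta_{t-1}\}}\cdots\mu_{\{\Theta_1\}},\qquad\eta_t=\psi_t\cdot\xi,\qquad w_t=b_{\eta_t}(\Theta_t).
\]
Let $\psi$ be the average of the $\psi_t$.

By scaling, assume that $M=1$. By \eqref{eq:commute}, $\delta_{(L\cup R)\setminus U}(\psi\cdot\xi)\le1$. It is therefore enough to improve this bound to $\frac12$ when $\delta\le k^{-2}$; we can then take $C=k^2$.

For $t\le k$, the twist $\Theta_t$ is conjugate to $\Theta_1$ by $O(k)$ moves within $L$ and within $R$. So $\|b_\xi(\Theta_t)\|\le2$ if $k$ is large. By \eqref{eq:commute}, the same bound holds at all the points $\eta_{t'}$. By \eqref{eq:sym},
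\[
\eps_t:=\|(\pi(\Theta_k)-1)w_t\|=\|(\pi(\Theta_t)-1)\pi(\psi_t)b_\xi(\Theta_k)\|,
\]
and Lemma~\ref{lem:alt} gives $\sum_t\eps_t^q\lesssim1$.

Let $S^t=S_{\{i\in L:\,i\le-t\}}\cup S_{\{i\in R:\,i\ge t\}}$. Its elements commute with $\Theta_1,\dots,\Theta_{t-1}$, so they move $\eta_t$ by at most $\delta$. The elements of $S^{t+1}$ also commute with $\Theta_t$, so $w_t$ is $2\delta$-invariant under $S^{t+1}$ by \eqref{eq:sym}. The twist $\Theta_{t+1}$ is conjugate to $\Theta_k$ by a word of length $O(k)$ in $S^{t+1}$. Hence $w_t$ is $O(\eps_t+1/k)$-invariant under $S^{t+1}\cup\{\Theta_{t+1}\}$. By Lemma~\ref{lem:dual}, $w_t^*$ is $O((\eps_t+1/k)^{1/q})$-invariant under this set.

By Lemma~\ref{lem:lantern}(i) for the pair $\{-t-1,-t-2\}$, the twist $T_{I_t\cup\{t+1\}}$ is a bounded word in the same set. We may thus apply Lemma~\ref{lem:lantern}(ii) at the point $\eta_t$, with $I=I_t$ and the pair $\{t+1,t+2\}$. This yields
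\[
\|w_t\|^2=\langle w_t^*,b_{\eta_t}(\Theta_t)\rangle\lesssim(\eps_t+1/k)^{1/q}.
\]

Finally, $T_{\{-t,t\}}$ is a bounded word in $S^t\cup\{\Theta_t\}$. This is clear for $t=1$. For $t\ge2$, Lemma~\ref{lem:lantern}(i) expresses $T_{I_{t-1}\cup\{t\}}$, $T_{I_{t-1}\cup\{-t\}}$ and then $T_{I_{t-1}}$ as such words, and we use the lantern relation for $\{-t\},I_{t-1},\{t\}$. By moves, every element of $S_{(L\cup R)\setminus U}$ is then a bounded word in $S^t\cup\{\Theta_t\}$. So $\delta_{(L\cup R)\setminus U}(\eta_t)\lesssim\|w_t\|+\delta$. The average over $t$ is $O(k^{-\kappa})$, which is at most $\frac12$ for large $k$.
\end{proof}

\section{Subsurfaces of small genus}\label{sec:small}
The second local result is the following. Its polynomial bounds are essential for us.

\begin{prop}\label{prop:small}
There is $C$ such that the following holds for $k\ge2$ and $0<\eps\le\frac12$. If $|I|\ge(k/\eps)^C$ and $\delta_I(\xi)\le1$, then there are $J\subset I$ with $|J|=k$ and a measure $\mu$ on $G_I$ such that
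\[
\delta_J(\mu\cdot\xi)\le\eps\qquad\text{and}\qquad\|\mu\cdot\xi-\xi\|\le(k/\eps)^C.
\]
\end{prop}

We deal first with the twists $T_K$, and then with the twists $Y_a$. Call a point $\eta$ \emph{$\eps$-planar} on $J$ if, for all distinct $a,b\in J$,
\[
\|b_\eta(T_a)\|,\ \|b_\eta(T_{ab})\|\le\eps,\qquad\|(\pi(Y_b)-1)b_\eta(Y_a)\|\le\eps.
\]

\begin{lemma}\label{lem:planar}
For $k\ge2$ and $0<\eps\le\frac12$ there are $d$ and $\rho$, with $d,1/\rho\le(k/\eps)^C$, such that the following holds. Suppose that $|D|=d$, that $\delta_D(\xi)\le1$, and that $\xi$ is $\rho$-local on $D$. Then there are $J\subset D$ with $|J|=2k$ and a measure $\mu$ on $G_D$ such that $\eta=\mu\cdot\xi$ is $\eps$-planar on $J$, with $\delta_J(\eta)\lesssim1$ and $\|\eta-\xi\|\lesssim d$.
\end{lemma}

\begin{lemma}\label{lem:glue}
Suppose that $|J|=2k$, that $\delta_J(\eta)\lesssim1$, and that $\eta$ is $\eps$-planar on $J$. Then there are $J'\subset J$ with $|J'|=k$ and a point $\zeta$ with $\|\zeta-\eta\|\lesssim k$ and $\delta_{J'}(\zeta)\lesssim k\eps$.
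\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:small} assuming the lemmas]
Apply Proposition~\ref{prop:local}, Lemma~\ref{lem:planar} and Lemma~\ref{lem:glue} in turn, with a parameter $\eps'$ in place of $\eps$. Then apply Lemma~\ref{lem:convert} to the points $\eta,\zeta$ and the set $S_{J'}$. We obtain an average of the $G_I$-orbit of $\xi$ at which $\delta_{J'}\lesssim Nk\eps'+k(k^2/N)^{1/q}$. Take $N$, and then $1/\eps'$, to be large powers of $k/\eps$. Each step moves the point by at most a power of $k/\eps$.
\end{proof}

\subsection{Averaging over spare handles}
Let $m$ be a power of $2$. Let $H$ be the union of five sets $H_{-2}<H_{-1}<H_0<H_1<H_2$ of $m$ handles each. For $K<H$, define
\[
Q_K=\frac1m\sum_{c\in H_0}\pi(B(K,c)),\qquad Q_K^-=\frac1m\sum_{c\in H_0}\pi(B(K,c)^{-1}).
\]

\begin{lemma}\label{lem:Q}
Let $\|v\|\le1$, and suppose that $v$ is $m^{-2}$-invariant under $S_H$. Then $Q_Kv$ is $O(m^{-\kappa})$-invariant under $S_{H_0}$ and under $B(K,e)$ for all $e\in H_0$. Moreover, $\|Q_Kv-Q_K^-v\|\lesssim m^{-\kappa}$.
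\end{lemma}
\begin{proof}
We may assume $K\ne\emptyset$. Put $v_c=\pi(B(K,c))v$, and let $v_A$ be the average of the $v_c$ over $c\in A$. Given increasing tuples $(c_i)$ and $(c_i')$ of the same length in $H$, we can move one handle at a time. This gives $f\in G_H$ of length $O(m)$ with $fB(K,c_i)f^{-1}=B(K,c_i')$ for all $i$, so that $\pi(f)v_{c_i}=v_{c_i'}+O(1/m)$. It follows that, for subsets $A<A'$ of $H$ of the same size $j$,
\[
\|v_A-v_{A'}\|=a_j+O(1/m),
\]
where $a_j$ is the maximum of these norms.

Let $A_1<A_2<A_3<A_4$ have size $j$, and put $x=v_{A_1\cup A_2}-v_{A_3\cup A_4}$. This vector is the midpoint of $v_{A_1}-v_{A_3}$ and $v_{A_2}-v_{A_4}$. It is also the midpoint of $v_{A_1}-v_{A_4}$ and $v_{A_2}-v_{A_3}$. Suppose that $\|x\|\ge(1-\theta)a_j$, where $\theta>0$ is a small enough constant. By \eqref{eq:uc}, both $v_{A_1}-v_{A_3}$ and $v_{A_1}-v_{A_4}$ are then within $a_j/4$ of $x$. So $\|v_{A_3}-v_{A_4}\|\le a_j/2$, which forces $a_j=O(1/m)$. In either case, $a_{2j}\le(1-\theta)a_j+O(1/m)$, and hence $a_m\lesssim m^{-\kappa}$.

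Write $\approx$ for equality up to $O(m^{-\kappa})$. We have shown that $Q_Kv\approx v_{H_1}\approx v_{H_2}=:w$. The set $H_0\cup H_1$ is unlinked with $K\cup c$ for $c\in H_2$, so $w$ is $m^{-2}$-invariant under $S_{H_0\cup H_1}$. By Lemma~\ref{lem:dual}, $w^*$ is $O(m^{-\kappa})$-invariant under this set. For $e\in H_0$ and $c\in H_1$, relation \eqref{eq:push} gives
\[
B(K,e)B(K,c)=B(K,\{e,c\})=fB(K,c)f^{-1}
\]
for a move $f\in G_{ec}$. Thus $\langle w^*,\pi(B(K,e))v_c\rangle\approx\langle w^*,v_c\rangle$. Averaging over $c\in H_1$, we get $\langle w^*,\pi(B(K,e))w\rangle\approx\|w\|^2$. By Lemma~\ref{lem:dual}, $\pi(B(K,e))w\approx w$. This proves the first assertion.

The same argument applies to $Q_K^-v$, with $H_{-1},H_{-2}$ in place of $H_1,H_2$, because $B(K,e)^{-1}B(K,c)^{-1}=B(K,\{c,e\})^{-1}$ for $c<e$. So $u=Q_Kv-Q_K^-v$ is $O(m^{-\kappa})$-invariant under every $B(K,e)$ with $e\in H_0$, and so is $u^*$. Hence $\|u\|^2=\langle u^*,Q_Kv-Q^-_Kv\rangle\approx\langle u^*,v-v\rangle=0$.
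\end{proof}

\subsection{The twists $T_K$}
\begin{proof}[Proof of Lemma~\ref{lem:planar}]
Split $D$ as $A_1<\dots<A_{2k}<H$, where $|A_j|=r$ and $H$ is as above. Put $A=\bigcup A_j$. We take $r$ to be a large power of $k/\eps$, and then $m$ comparable to a large power of $|A|$, and we let $\rho=m^{-3}$. In this proof, $\approx$ means equality up to $O(|A|^Cm^{-\kappa})$. By our choices, such errors are much smaller than $\eps$. Write $b=b_\xi$. For $K\subset A$, put
\[
\eta_K=\frac1m\sum_{c\in H_0}B(K,c)\cdot\xi,\qquad\beta(K)=\eta_K-\xi.
\]
Then $\|\beta(K)\|\lesssim|K|$.

\emph{Step 1.} Let $K=L\cup I\cup R$ with $L<I<R$, so that $I$ is an interval of $K$. We claim that, for $g\in G_I$ of length $O(|A|)$,
\begin{equation}\label{eq:QK}
Q_Kb(g)\approx Q_Ib(g).
\end{equation}
By \eqref{eq:push}, $B(K,c)=B(L,c)B(I,c)B(R,c)$. The sets $L\cup c$, $R\cup c$ and $H$ are unlinked with $I$. By \eqref{eq:local}, $b(g)$ is almost invariant under $B(L,c)$ and $B(R,c)$, and Lemma~\ref{lem:Q} applies to $b(g)/|g|$. Therefore
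\[
Q_Kb(g)\approx Q_{L\cup I}b(g)\approx Q^-_{L\cup I}b(g)\approx Q_I^-b(g)\approx Q_Ib(g).
\]

\emph{Step 2.} We show that $b_{\eta_K}(T_i)\approx0$ and $b_{\eta_K}(T_{ij})\approx0$ for all $i,j\in K$. Let $I$ be a non-empty interval of $K$. As $T_I$ commutes with $B(K,c)$, Step 1 gives
\[
b_{\eta_K}(T_I)=Q_Kb(T_I)\approx Q_Ib(T_I)=:w.
\]
By Lemmas~\ref{lem:Q} and~\ref{lem:dual}, $w^*$ is almost invariant under $S_{H_0}$ and under all $B(I,e)$ with $e\in H_0$. In particular, $\|w\|^2\approx\langle w^*,b(T_I)\rangle$. Write $T_{I\cup e}=T_IB'$ with $B'=B(I,e)T_e$. Since $T_I$ commutes with $B'$ and $Y_e$, the braid relation between $T_{I\cup e}$ and $Y_e$ becomes
\[
T_I\,B'Y_eB'=Y_eB'Y_e.
\]
So $w^*$ is almost invariant under $T_I$, and then under $T_{I\cup e}$. Lemma~\ref{lem:lantern}(ii) now gives $w\approx0$.

This settles the case of intervals. If $i<j$ are not consecutive in $K$, let $M$ be the set of handles of $K$ between them. The lantern relation for $\{i\},M,\{j\}$ expresses $T_{ij}$ through six twists of intervals.

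\emph{Step 3.} We show that $\beta$ is additive up to a bounded error. For non-empty $I\subset A$, a product of $|I|-1$ moves gives $f_I\in G_I$ that conjugates $T_{X\cup\{\max I\}}$ to $T_{X\cup I}$ for every set $X$ outside the span of $I$. Put $\phi(I)=(1-Q_I)b(f_I)$ and $\phi(\emptyset)=0$. By \eqref{eq:local},
\begin{equation}\label{eq:Yinv}
\pi(Y_a)\phi(I)\approx\phi(I)\quad\text{and}\quad\pi(Y_a)\beta(I)\approx\beta(I)\qquad\text{for }a\in A\setminus I.
\end{equation}
Let $K$ be the union of non-empty sets $K_1<\dots<K_s$. Put $f=\prod f_{K_j}$ and $K'=\{\max K_1,\dots,\max K_s\}$. Then $B(K,c)=fB(K',c)f^{-1}$, and the cocycle relation gives
\[
\beta(K)=(1-Q_K)b(f)+\pi(f)\beta(K').
\]
We have $b(f)\approx\sum_jb(f_{K_j})$ by \eqref{eq:local}. Together with \eqref{eq:QK}, this shows that
\begin{equation}\label{eq:additive}
\Big\|\beta(K)-\sum_{j=1}^s\phi(K_j)\Big\|\lesssim s.
\end{equation}
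For $a\in K$, apply this to the partition of $K$ into $\{a\}$ and the parts to its left and right. Since $\phi(\{a\})=0$, it follows from \eqref{eq:Yinv} that
\begin{equation}\label{eq:Ybound}
\|b_{\eta_K}(Y_a)\|\le1+\|(\pi(Y_a)-1)\beta(K)\|\lesssim1.
\end{equation}

\emph{Step 4.} Let $K$ be a uniformly random subset of $A$. By \eqref{eq:additive}, the function $F(K)=\beta(K)-\sum_j\phi(K\cap A_j)$ has norm $O(k)$. For a set $J=\{a_1,\dots,a_{2k}\}$ with $a_j\in A_j$, let $\E_J$ denote expectation conditioned on $J\subset K$. Let $\E_{J,j}$ denote expectation conditioned on $K\cap J=J\setminus a_j$.

Fix the $a_i$ with $i\ne j$. By Lemma~\ref{lem:cube}(i), the average of $\|\E_JF-\E_{J,j}F\|$ over $a_j\in A_j$ is $O(kr^{-1/q})$. We can therefore choose $J$ so that
\[
\sum_j\|\E_JF-\E_{J,j}F\|\lesssim k^2r^{-1/q}.
\]
Put $\eta=\E_J\eta_K$. By Step 2, \eqref{eq:Ybound} and convexity, $\eta$ has all the required properties, except possibly the bound on $(\pi(Y_b)-1)b_\eta(Y_a)$.

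Let $a=a_j$ and $\alpha=\E_J\phi(K\cap A_j)-\E_{J,j}\phi(K\cap A_j)$. Then
\[
\eta-\xi=\E_{J,j}\beta+\alpha+O(k^2r^{-1/q}).
\]
By \eqref{eq:Yinv}, the first term is almost invariant under $Y_a$. So
\[
b_\eta(Y_a)\approx b(Y_a)+(\pi(Y_a)-1)\alpha+O(k^2r^{-1/q}).
\]
For $b\in J\setminus a$, the first two terms on the right are almost invariant under $Y_b$, by locality and \eqref{eq:Yinv}. The lemma follows from the choice of $r$.
\end{proof}

\subsection{The twists $Y_a$}
To prove Lemma~\ref{lem:glue}, we split the cocycle into one piece for each handle, and show that each piece is close to a coboundary. We need the following observation.

\begin{lemma}\label{lem:halftwist}
Let $a\ne c$ be handles. There are signs $e,e'$ such that the following holds whenever $a,c,b$ are distinct and in cyclic order. Let $z'$ be the convex curve around $a^-$ and $b^+$. Then $(T_aY_a)^{3e'}$ takes $z_{ab}$ to $z'$, and $(Y_aT_aT_{ac}Y_a)^e$ takes $z'$ to $z_{abc}$.
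\end{lemma}
\begin{proof}
The element $(T_aY_a)^3$ of $G_a$ preserves $z_a$ and exchanges its two sides. Its square is the twist about $\partial\Sigma_a$. So it acts as a half twist exchanging the holes $a^-$ and $a^+$, up to twists about these holes. This gives the first claim.

Let $d$ be the convex curve around $a^-,a^+,c^+$. The chain $z_a,y_a,z_{ac}$ fills a two-holed torus with boundary curves $d$ and $z_c$. By the braid relations, $\omega=Y_aT_aT_{ac}Y_a$ exchanges $z_a$ and $z_{ac}$, and $\omega^2T_a^2T_{ac}^2=(T_aY_aT_{ac})^4$. By the chain relation, this element is the product of the twists about $d$ and $z_c$. Hence $\omega$ preserves the pair of pants bounded by $d$, the hole $a^-$ and $z_{ac}$. It acts there as a half twist exchanging the last two boundary components, up to twists about them. The curves $z'$ and $z_{abc}$ agree outside $d$, and inside they encircle $a^-$ and $z_{ac}$ respectively. One of the two half twists therefore takes $z'$ to $z_{abc}$.
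\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:glue}]
Write $J=\{a_1<c_1<\dots<a_k<c_k\}$ and $J'=\{a_1,\dots,a_k\}$. Consider the free group on the letters $Y_a$ with $a\in J$ and $T_I$ with $I\subset J$, $1\le|I|\le3$. It acts on $E$ through $G_J$. By the lantern relation, $\|b_\eta(T_I)\|\lesssim\eps$ for all letters $T_I$. For $a\in J$, let $b^a$ be the cocycle on this free group that sends $Y_a$ to $b_\eta(Y_a)$ and all other letters to $0$.

Call a word \emph{admissible} if it is a commutator $[Y_b,Y_{b'}]$, or if it has bounded length, is trivial in $G_J$, and involves the letter $Y_b$ for at most one handle $b$. For every admissible word $w$ we have
\begin{equation}\label{eq:admissible}
\|b^a(w)\|\lesssim\eps.
\end{equation}
If $Y_a$ does not occur in $w$, this is trivial. For a commutator of $Y_a$ and $Y_b$, the norm equals $\|(\pi(Y_b)-1)b_\eta(Y_a)\|$. In the remaining case, $b^a(w)$ differs from $b_\eta(w)=0$ only by the contributions of the letters $T_I$.

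Write $w\equiv w'$ if the two words differ by boundedly many insertions and deletions of admissible words and their inverses. By \eqref{eq:admissible}, this implies $b^a(w)=b^a(w')+O(\eps)$.

Fix $a=a_i$ and $c=c_i$. Put $s_1=T_a$, $s_2=Y_a$, $s_3=T_{ac}$ and $s_4=Y_c$. These letters satisfy the defining relations of the braid group on five strands, and all those relations are admissible. With the signs from Lemma~\ref{lem:halftwist}, put
\[
\iota=(s_1s_2)^{3e'},\qquad\omega=s_2s_1s_3s_2,\qquad\sigma=\omega^e\,s_4^es_3^e\,\iota.
\]
We claim that, for every letter $s\in S_{J'}$, there is a letter $s'\ne Y_a$ with $\sigma s\sigma^{-1}\equiv s'$.
\begin{itemize}
\item If $s\in S_{J'\setminus a}$, then $s$ commutes with $s_1,\dots,s_4$ by admissible relations. Take $s'=s$.
\item By the braid relations, $\iota$ commutes with $s_1$ and $s_2$, and $\omega^es_4^es_3^e\equiv(s_2^es_3^es_4^e)(s_1^es_2^es_3^e)$. So $\sigma s_1\sigma^{-1}\equiv s_3$ and $\sigma s_2\sigma^{-1}\equiv s_4$.
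\item Let $s=T_{ab}$ with $b\in J'\setminus a$. The word $t=\iota s\iota^{-1}$ represents the twist about $z'$, which is disjoint from $z_{ac}$. So $[t,s_3]$ is admissible. Each letter of $t$ commutes with $s_4$ by an admissible relation. Finally, $\omega^et\omega^{-e}T_{abc}^{-1}$ is admissible by Lemma~\ref{lem:halftwist}. Take $s'=T_{abc}$.
\end{itemize}
Put $u_a=b^a(\sigma^{-1})$, so that $\|u_a\|\lesssim1$. Since $s\equiv\sigma^{-1}s'\sigma$ and $b^a(s')=0$, we obtain
\[
b^a(s)=(1-\pi(s))u_a+O(\eps)\qquad\text{for all }s\in S_{J'}.
\]
On the other hand, $b_\eta(s)=\sum_{a\in J'}b^a(s)+O(\eps)$ for these letters. So $\zeta=\eta+\sum_{a\in J'}u_a$ is as required.
\end{proof}

\section{The group $\Mod(\Sigma_n)$}\label{sec:global}
We now prove Theorem~\ref{thm:B}. For $m\ge1$, put
\[
\Delta_m(\xi)=\max\{\delta_{ij}(\xi):1\le|i-j|\le m\}.
\]
Thus $\Delta_1$ measures the displacement under the short generators, and $\Delta_n=\delta_{[n]}$ measures it under the long ones. The two global steps are as follows. In both, $C_n$ is a constant that may depend on all the parameters, but not on the action or on $\xi$.

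\begin{prop}\label{prop:long}
For every $\theta>0$ there is $C_\theta=C_\theta(q,\gamma)$ such that, for all $n$ and $\xi$, some point $\eta$ satisfies $\Delta_n(\eta)\le C_\theta n^\theta\Delta_1(\xi)$ and $\|\eta-\xi\|\le C_n\Delta_1(\xi)$.
\end{prop}

\begin{prop}\label{prop:short}
There is $\kappa_0=\kappa_0(q,\gamma)>0$ such that, for all large $n$ and all $\xi$, some point $\eta$ satisfies $\Delta_1(\eta)\lesssim n^{-\kappa_0}\Delta_n(\xi)$ and $\|\eta-\xi\|\le C_n\Delta_n(\xi)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:B} assuming the propositions]
Take $\theta=\kappa_0/2$, and let $n$ be large in terms of $q$ and $\gamma$. The two propositions associate with every $\xi$ a point $\xi'$ such that $\Delta_1(\xi')\le\frac12\Delta_1(\xi)$ and $\|\xi'-\xi\|\le C_n\Delta_1(\xi)$. Iteration gives a Cauchy sequence. At its limit $\Delta_1$ vanishes, so the limit is fixed by $\Mod(\Sigma_n)$. The mapping class groups of the closed and the once-punctured surface of genus $n$ are quotients of $\Mod(\Sigma_n)$, so they have property F$_E$ as well.
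\end{proof}

The price of Proposition~\ref{prop:small} is that the generators joining $J$ to the other handles may have large displacement. Both propositions use the following improvement, which repairs this.

\begin{lemma}\label{lem:pool}
For $k\ge2$ and $0<\eps\le\frac12$ there is $N\le(k/\eps)^C$ with the following property. Let $Z$ be a set of $N$ handles, let $o>Z$ be a handle, and suppose that $\delta_{Z\cup o}(\xi)\le1$. Then there are $P\subset Z$ with $|P|=k$ and a measure $\mu$ on $G_Z$ such that
\[
\delta_P(\mu\cdot\xi)\le\eps,\qquad\delta_{P\cup o}(\mu\cdot\xi)\lesssim1,\qquad\|\mu\cdot\xi-\xi\|\le N.
\]
\end{lemma}
\begin{proof}
With $C$ as in Proposition~\ref{prop:small}, choose $\ell\lesssim\log(k/\eps)$ so that $2^\ell\ge N_1:=\lceil((k+k_1\ell)/\eps)^C\rceil$. Apply that proposition to the first $N_1$ handles of $Z$. We obtain a set $L$ of $k+k_1\ell$ handles and a point $\xi'$ with $\delta_L(\xi')\le\eps$ and $\|\xi'-\xi\|\le N_1$. Let $R$ consist of the next $k_1\ell$ handles of $Z$ and of $o$. Then $\delta_R(\xi')\le1$ and $\delta_{L\cup R}(\xi')\le1+2N_1$.

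Apply Proposition~\ref{prop:link} to $L$ and $R$, and let $P$ consist of the first $k$ handles of $L$. By \eqref{eq:commute}, $\delta_P$ does not increase. The total distance travelled is $O(N_1)$, so a large multiple of $N_1$ serves as $N$.
\end{proof}

\subsection{The long generators}
\begin{lemma}\label{lem:scale}
There is $C_0=C_0(q,\gamma)$ such that for every integer $\Lambda\ge2$ there is $m_0$ with the following property. For all $m\ge m_0$ and all $\xi$, some point $\eta$ satisfies $\Delta_{\Lambda m}(\eta)\le C_0\Delta_m(\xi)$ and $\|\eta-\xi\|\le C_n\Delta_m(\xi)$.
\end{lemma}
\begin{proof}
We may assume that $n>m$ and $\Delta_m(\xi)=1$. Implied constants do not depend on $\Lambda$. Let $\eps=1/\Lambda$, $\ell=\lceil\log_2\Lambda\rceil$ and $k=2k_1\ell+1$, and take $N$ from Lemma~\ref{lem:pool}. Put $m'=\lfloor m/4\rfloor$, and choose $m_0$ so that $m'>(N+1)^2$.

Fix a residue $u$ modulo $m'$. Let $o_1<o_2<\cdots$ be the handles greater than $N$ that are congruent to $u$. Let $Z_j$ consist of the $N$ handles just before $o_j$. Call a handle \emph{free} if it lies in no $Z_j$. Lemma~\ref{lem:pool} gives sets $P_j\subset Z_j$ and measures $\mu_j$. At the point $\zeta=\prod\mu_j\cdot\xi$, we have by \eqref{eq:commute}
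\[
\delta_{P_j}\le\eps,\qquad\delta_{P_j\cup o_j}\lesssim1,\qquad\delta_{ii'}\le1\ \text{ for free $i,i'$ with }|i-i'|\le m.
\]
By \eqref{eq:path}, applied to paths through $o_j$ and $o_{j+1}$, we get $\delta_{P_j\cup P_{j+1}}(\zeta)\lesssim1$.

Let $\psi_j$ and $U_j$ be given by Proposition~\ref{prop:link} for $L=P_j$ and $R=P_{j+1}$. If $p_j$ is the middle handle of $P_j$, then $p_j<U_j<p_{j+1}$. Put $\eta_u=\prod\psi_j\cdot\zeta$. Then
\[
\delta_{p_jp_{j+1}}(\eta_u)\lesssim1/\Lambda\qquad\text{and}\qquad\|\psi_j\cdot\zeta-\zeta\|\lesssim1+\ell\eps\lesssim1.
\]

Let $i$ be any handle, and choose $j$ with $o_j$ nearest to $i$. If $i$ is free, then $\delta_{ip_j}(\zeta)\lesssim1$, by the path through $o_j$. Otherwise $i\in Z_j$, and $\delta_{ip_j}(\zeta)\le1+2N$. All but boundedly many of the sets $U_{j'}$ are unlinked with $\{i,p_j\}$. So passing from $\zeta$ to $\eta_u$ adds only $O(1)$ to these bounds.

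Two handles $i,i'$ with $|i-i'|\le\Lambda m$ are joined by a path through $O(\Lambda)$ consecutive handles $p_j$. By \eqref{eq:path}, $\delta_{ii'}(\eta_u)$ is $O(1)$ if both are free, and $O(N)$ in any case. A given handle fails to be free for at most $N$ of the $m'>N^2$ residues $u$. So the average $\eta$ of the points $\eta_u$ satisfies $\Delta_{\Lambda m}(\eta)\lesssim1$. The bound on $\|\eta-\xi\|$ follows from \eqref{eq:radius}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:long}]
Choose $\Lambda$ with $C_0\le\Lambda^\theta$. By \eqref{eq:path}, $\Delta_{m_0}(\xi)\lesssim m_0\Delta_1(\xi)$. Apply Lemma~\ref{lem:scale} successively with $m=m_0,\Lambda m_0,\Lambda^2m_0,\dots$. After $\lceil\log_\Lambda n\rceil$ steps, all pairs of handles are covered.
\end{proof}

\subsection{The short generators}
An almost fixed family of handles can be used to produce an almost fixed point for any other, much smaller, family. The next lemma does so at sublinear cost.

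\begin{lemma}\label{lem:transfer}
Let $0<\eps\le\frac12$ and $\ell=\lceil\log_2(1/\eps)\rceil$. Let $V$ be an interval of $[n]$ with $2\le|V|\le r$, and let $P$ be a set of $r(2k_1\ell+1)$ handles disjoint from $V$. Suppose that $\delta_P(\zeta)\le\eps$ and $\delta_{P\cup V}(\zeta)\lesssim1$. Then there is a point $\zeta'$ such that
\[
\|\zeta'-\zeta\|\lesssim\ell\,r^{1-1/q}\qquad\text{and}\qquad\delta_{\{i,i+1\}}(\zeta')\lesssim\eps\ \text{ whenever }i,i+1\in V.
\]
\end{lemma}
\begin{proof}
After a cyclic relabelling, $V=\{1,\dots,s\}<P$. Choose subsets $P_s<\dots<P_1$ of $P$, each with $2k_1\ell+1$ handles. Because their order is reversed, the sets $\{i\}\cup P_i$ are pairwise unlinked. Let $p_i=\min P_i$ and $J_i=\{i\}\cup(P_i\setminus p_i)$. There is a move $f_i\in G_{ip_i}$ that conjugates $S_{P_i}$ to $S_{J_i}$. The point $\zeta_1=f_1\cdots f_s\cdot\zeta$ then satisfies
\[
\delta_{J_i}(\zeta_1)=\delta_{P_i}(\zeta)\le\eps\qquad\text{and}\qquad\delta_{J_i\cup J_{i+1}}(\zeta_1)\lesssim1.
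\]
The second bound holds because all the moves except $f_i$ and $f_{i+1}$ commute with $G_{J_i\cup J_{i+1}}$.

List $J_{i+1}\cup J_i$ in the cyclic order $i+1$, $P_{i+1}\setminus p_{i+1}$, $P_i\setminus p_i$, $i$. Apply Proposition~\ref{prop:link} with $L=J_{i+1}$ and $R=J_i$, and call the resulting measure and set $\psi_i$ and $U_i$. The sets $U_i$ lie in $P$ and follow one another. Hence $\zeta'=\prod\psi_i\cdot\zeta_1$ satisfies $\delta_{\{i,i+1\}}(\zeta')\lesssim2^{-\ell}+\eps\lesssim\eps$.

The measure $\prod\psi_i$ is a product of $\ell$ measures, each supported on products of fewer than $r$ bounded words in pairwise unlinked sets of $2k_1$ handles. The element $f_1\cdots f_s$ is a similar product, for sets of three handles inside the $\{i\}\cup P_i$. Lemma~\ref{lem:sublinear} and \eqref{eq:radius}, both applied at $\zeta$, give the bound on $\|\zeta'-\zeta\|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:short}]
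Assume that $\Delta_n(\xi)=1$. For an integer $r\ge2$, put $\eps=r^{-2q-2}$, $\ell=\lceil\log_2(1/\eps)\rceil$ and $k=r(2k_1\ell+1)$. The number $N$ from Lemma~\ref{lem:pool} satisfies $r\le N\le r^{C_1}$ for a constant $C_1$. Take $r=\lfloor n^{1/(3C_1)}\rfloor$, so that $N\le n^{1/3}$.

Choose $o$ uniformly in $\{N+1,\dots,n\}$, and let $Z$ consist of the $N$ handles just before it. Lemma~\ref{lem:pool} gives $P\subset Z$ and a point $\zeta$ with $\delta_P(\zeta)\le\eps$ and $\|\zeta-\xi\|\le N$. By \eqref{eq:commute} and \eqref{eq:path}, we also have $\delta_{P\cup([n]\setminus Z)}(\zeta)\lesssim1$.

Choose a residue $u$ modulo $r$, uniformly and independently of $o$. Cut $[n]\setminus Z$ after every handle congruent to $u$. This divides it into intervals $V$ of $[n]$ with $|V|\le r$. For each $V$ with at least two handles, apply Lemma~\ref{lem:transfer}. Then apply Lemma~\ref{lem:convert} to the short generators of $V$, with $\lceil r^{2q+1}\rceil$ steps. We obtain a measure $\mu_V$ on $G_V$ such that
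\[
\|\mu_V\cdot\zeta-\zeta\|\lesssim r^{1-1/q}\log r\qquad\text{and}\qquad\delta_{\{i,i+1\}}(\mu_V\cdot\zeta)\lesssim1/r\ \text{ for }i,i+1\in V.
\]
These measures no longer involve $P$, so their supports commute with one another. Put $\eta_{o,u}=\prod_V\mu_V\cdot\zeta$.

Fix $i<n$. At most two of the $\mu_V$ fail to commute with $G_{\{i,i+1\}}$. There are three cases for $\delta_{\{i,i+1\}}(\eta_{o,u})$.
\begin{itemize}
\item If $i$ and $i+1$ lie in the same interval $V$, it is $O(1/r)$.
\item If they lie in two different intervals, it is $O(r^{1-1/q}\log r)$. This has probability at most $1/r$.
\item If one of them lies in $Z$, it is $O(N)$. This has probability $O(N/n)$.
\end{itemize}
By convexity, the average $\eta$ of the points $\eta_{o,u}$ satisfies
\[
\Delta_1(\eta)\lesssim r^{-1/q}\log r+N^2/n\lesssim n^{-\kappa_0}
\]
for some $\kappa_0>0$. The bound on $\|\eta-\xi\|$ follows from \eqref{eq:radius}.
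\end{proof}

\section{Proof of Theorem~\ref{thm:A}}\label{sec:A}
We need a version of the invariant renorming in \cite[Proposition 2.3]{BFGM} with moduli of power type. The interpolation step in its proof is the one from \cite{CR}.

\begin{lemma}\label{lem:renorm}
Let $E$ be super-reflexive and $\lambda\ge1$. There are $q$ and $\gamma$ with the following property. For every group of linear operators on $E$ of norm at most $\lambda$, the complexification of $E$ has an equivalent invariant $(q,\gamma)$-uniform norm.
\end{lemma}
\begin{proof}
By \cite{Pis75}, the complexification and its dual have equivalent norms that satisfy \eqref{eq:uc} for some $q_0$ and $\gamma_0$. Replace each of them by its supremum over the group and the unimodular scalars. The new norms are invariant, and they satisfy \eqref{eq:uc} with $q_0$ and a constant $\gamma$ that depends only on $E$ and $\lambda$. We thus have two equivalent invariant norms on the complexification: the first satisfies \eqref{eq:uc}, and the dual of the second does.

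Take their complex interpolation with parameter $\frac12$, which is again invariant. Inequality \eqref{eq:uc} says that $(x,y)\mapsto(\frac{x+y}2,\frac{x-y}2)$ is a contraction between two weighted $\ell^{q_0}$-sums. For any norm, the same map is a contraction between $\ell^\infty$-sums. By the interpolation and duality theorems \cite[Theorems 5.1.2 and 4.5.1]{BL}, the interpolated norm and its dual satisfy \eqref{eq:uc} with $2q_0$ and $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Suppose first that $\Gamma=\Mod_g$. An action on $E$ by $\lambda$-Lipschitz affine maps extends to the complexification. There it is isometric for the norm of Lemma~\ref{lem:renorm}. If $g$ is large in terms of $E$ and $\lambda$, Theorem~\ref{thm:B} gives a fixed point. Its real part is a fixed point in $E$.

Now let $\Gamma$ have finite index in $G=\Mod_g$. The group $G$ acts by left translation on the affine space of maps $F\colon G\to E$ with $F(xh)=h^{-1}\cdot F(x)$ for all $h\in\Gamma$. A choice of coset representatives identifies this space with $\ell^2(G/\Gamma;E)$, and the action is by $\lambda$-Lipschitz affine maps. After adding a summand with trivial action, we may regard it as an action on $\ell^2(E)$. This space is super-reflexive and does not depend on $\Gamma$. So the first case gives a fixed point once $g$ is large in terms of $E$ and $\lambda$. A fixed map $F$ is constant, and its value is fixed by $\Gamma$.
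\end{proof}

\section{Expanders and hyperbolic targets}\label{sec:exp}
Let $\Gamma$ be a group with a finite generating set $S$. Its finite Schreier graphs are \emph{expanders with respect to $E$} if there is $c>0$ such that, for every finite index subgroup $\Gamma'<\Gamma$ and every map $f\colon\Gamma/\Gamma'\to E$,
\begin{equation}\label{eq:poincare}
\sum_{s\in S}\sum_{x\in\Gamma/\Gamma'}\|f(sx)-f(x)\|^2\ge c\inf_{v\in E}\sum_{x\in\Gamma/\Gamma'}\|f(x)-v\|^2.
\end{equation}
Mapping class groups are residually finite, so in our case these graphs have unbounded size.

\begin{proof}[Proof of Corollary~\ref{cor:C}]
By Theorem~\ref{thm:A}, $\Gamma$ has property F$_{\ell^2(E)}$ when $g$ is large. By \cite[Theorem 1.3]{BFGM}, every isometric representation $\pi$ of $\Gamma$ on $\ell^2(E)$ then has spectral gap. This means that $\max_{s\in S}\|\pi(s)f-f\|$ is at least a constant multiple of the distance from $f$ to the invariant vectors. Apply this to the $\ell^2$-sum of the representations $\ell^2(\Gamma/\Gamma';E)$, over the countably many finite index subgroups $\Gamma'$. We obtain \eqref{eq:poincare}, which is (i).

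By \cite{Yu}, the hyperbolic group $H$ has a proper affine isometric action on an $\ell^p$-space for some $p\in[2,\infty)$. Let $g$ be large enough for Theorem~\ref{thm:A} to apply to that space. The image of any homomorphism $\Gamma\to H$ then fixes a point. By properness it is finite, which is (ii).
\end{proof}

\end{document}
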